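\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\one{{\mathbf 1}}
\def\kk{{\mathbf k}}
\def\cc{{\mathbf c}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\cp}{cp}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{A sharp bound for sums and reciprocal sums of complex numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any two sets $A,B$ of $n$ nonzero complex numbers satisfy
$|A+B|\cdot|1/A+1/B|\geq n^{3-o(1)}$. The exponent $3$ is best possible.
In particular, both $|A+1/A|$ and $\max\{|A+A|,|1/A+1/A|\}$ are at least $n^{3/2-o(1)}$.
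Incidence bounds on Cartesian products give the exponent $5/4$ for these problems, and their refinements give about $1.29$.
Our proof uses no incidence bound. It combines the product formula in number fields with a hypercontractive inequality that comes from an extremal problem for entropy.
\end{abstract}

\section{Introduction}

Many lower bounds of sum-product type are obtained by counting incidences between curves and a Cartesian product.
This approach is due to Elekes \cite{E97}.
Elekes, Nathanson, and Ruzsa \cite{ENR} used it to show that a set of real numbers and its image under a strictly convex function cannot both have few sums.
For the function $1/x$ and a set $A$ of $n$ nonzero real numbers, writing $1/A:=\{1/a:a\in A\}$, they obtain
\begin{equation}\label{eq:ENR}
|A+A|\cdot|1/A+1/A|=\Omega(n^{5/2})\qquad\text{and}\qquad |A+1/A|=\Omega(n^{5/4}).
\end{equation}
Elekes \cite[Problem 2.10]{E02} asked for such bounds over $\C$.
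Solymosi and de Zeeuw \cite{SZ} derived \eqref{eq:ENR} for complex sets from their incidence bound for algebraic curves on Cartesian products.

For real sets, higher energies have improved \eqref{eq:ENR} by modest amounts.
Li and Roche-Newton \cite{LR} raised the exponent $5/4$ to $24/19$, and Stevens and Warren \cite{SW} raised it to $49/38$, which corresponds to $49/19$ for the product.
See \cite{Bl,Cu} for later refinements of this method.
Zhi \cite{Zh} treats reciprocal sumsets over arbitrary fields, using the incidence theorem of Lewko \cite{Le}.
All of these arguments rest on bounds of Szemer\'edi-Trotter type, and all the exponents for $|A+1/A|$ that we are aware of are below $4/3$.

We determine the correct exponent for the product in \eqref{eq:ENR}.

\begin{theorem}\label{thm:intro}
Let $A,B\subset\C\setminus\{0\}$ with $|A|=|B|=n$. For every $\eps>0$ we have
\[|A+B|\cdot|1/A+1/B|=\Omega_\eps(n^{3-\eps}).\]
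\end{theorem}

The example $A=B=\{1,\dots,n\}$ shows that the exponent $3$ cannot be increased.
The choices $B=A$ and $B=1/A$ give the following.

\begin{corollary}\label{cor:intro}
Let $A\subset\C\setminus\{0\}$ with $|A|=n$. For every $\eps>0$ we have
\[\max\{|A+A|,|1/A+1/A|\}=\Omega_\eps(n^{3/2-\eps})
\quad\text{and}\quad |A+1/A|=\Omega_\eps(n^{3/2-\eps}).\]
\end{corollary}

These bounds are new even for sets of integers.
For comparison, for $\max\{|A+A|,|AA|\}$ over the reals, the exponent $4/3$ of Solymosi \cite{So} was recently raised to $135/101$ \cite{ZWZ}, and the exponent $2$ is known to be false \cite{BSSZ}.
We do not claim that the exponent $3/2$ in Corollary \ref{cor:intro} is optimal.
Our results extend to all non-affine M\"obius functions, but the proof does not cover rational functions of higher degree.

The arithmetic part of our argument builds on the proof of the weak pinned distance theorem by OpenAI \cite{O}.
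From there we take the passage to a number field, the random grids at archimedean places, the resulting additive identity (Lemma \ref{lem:phi}(b)), and the idea of reading that identity as a variance bound.
Similar uses of positivity occur in equidistribution theory \cite{FR}.
In \cite{O}, the product formula is applied to the fibers of one function at a fixed point.
Here there are no such fibers, since $x-t$ and $1/x-1/t$ are both injective in $x$, and we have to compare two different functions.
We do this with Lemma \ref{lem:entropy}.
Its proof uses the duality between entropy inequalities and hypercontractivity \cite{AG,CC}, and a long random walk in the spirit of \cite{ABS}.

Section \ref{sec:warmup} proves a special case that displays the counting behind the exponent $3$.
Section \ref{sec:tools} contains our tools, and Section \ref{sec:main} the proof of the main bound.
Section \ref{sec:applications} gives two applications.

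\section{Warmup: Coprime fractions}\label{sec:warmup}

Replacing $B$ by $-B$, we may work with differences instead of sums.
The reason for the bound is that $x-t$ and $1/x-1/t$ have essentially the same numerator, and that this numerator together with $t$ essentially determines $x$.
In the following situation both statements hold exactly.

\begin{theorem}\label{thm:warmup}
Let $N\geq2$, and let $A$ and $B$ each consist of $n$ reduced fractions $p/q$ with $N\leq p,q<2N$.
Assume that every numerator in $A$ is coprime to every numerator in $B$, and likewise for the denominators. Then
\[|A-B|\cdot|1/A-1/B|\geq n^3/2.\]
\end{theorem}

\begin{proof}
For $x=p/q\in A$ and $t=p'/q'\in B$, set $\nu:=pq'-p'q$.
The fractions $x-t=\nu/(qq')$ and $1/x-1/t=-\nu/(pp')$ are reduced, so each of them determines $\nu$.
Let $E_\nu$ be the set of pairs $(x,t)$ with a given $\nu$, and let $a_\nu$ and $b_\nu$ count the values that the two fractions take on $E_\nu$.
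The two values determine $x-t$ and $xt$, so $|E_\nu|\leq 2a_\nu b_\nu$.
For fixed $t$ and $\nu$, two solutions $(p,q)$ differ by an integer multiple of $(p',q')$, so at most one is in the allowed range. Hence $|E_\nu|\leq n$.
By Cauchy-Schwarz,
\[n^2=\sum_\nu|E_\nu|\leq\sum_\nu(2na_\nu b_\nu)^{1/2}
\leq\big(2n\,|A-B|\,|1/A-1/B|\big)^{1/2}.\qedhere\]
\end{proof}

In general we will work in a number field of unknown degree, with elements of unknown height.
The two differences will then only determine an approximation to a part of the numerator, and the Cauchy-Schwarz step needs a more robust replacement.

\section{Definitions and tools}\label{sec:tools}

\subsection{Heights}

We write $a_+:=\max\{a,0\}$, and $\one[\,\cdot\,]$ for the indicator of a condition.
Let $K$ be a number field.
For each place $v$, let $|\cdot|_v$ extend a standard absolute value of $\Q$, and set
\[w_v:=[K_v:\Q_v]/[K:\Q],\qquad \ell_v(x):=-\log|x|_v .\]
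The weights of the archimedean places sum to $1$.
For $x\in K^*$, the product formula states that $\sum_vw_v\ell_v(x)=0$, and the \emph{height} of $x$ is
\[h(x):=\sum_vw_v\log^+|x|_v=\frac12\sum_vw_v|\ell_v(x)|.\]
We have $h(xy^{\pm1})\leq h(x)+h(y)$ and $h(x\pm y)\leq h(x)+h(y)+\log2$; see \cite[Chapter 1]{BG}.
None of our implicit constants will depend on $K$.

The first lemma will let us put all elements at a common scale. Its proof uses Ruzsa's covering argument.

\begin{lemma}\label{lem:cover}
Let $Z,T\subset K^*$ be finite with $|Z|^2|T|>|T-Z|\cdot|1/T-1/Z|$.
If all elements of $Z$ have height at most $H$, where $H\geq1$, then some element of $T$ has height $O(H)$.
\end{lemma}

\begin{proof}
Take a maximal $U\subset T$ for which the sets $u-Z$, $u\in U$, are disjoint.
Then $|U|\leq|T-Z|/|Z|$ and $T\subset U+Z-Z$.
Similarly, $1/T$ is covered by at most $|1/T-1/Z|/|Z|$ translates of $1/Z-1/Z$.
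By the assumption, two distinct $t,t_1\in T$ lie in a common translate in both coverings.
So $a:=t-t_1$ and $b:=1/t_1-1/t$ have height $O(H)$.
Since $t^2-at-a/b=0$, we get $h(t)\leq h(a)+h(a/b)+\log2=O(H)$.
\end{proof}

\subsection{Nested partitions}

At a non-archimedean place, the balls form a nested family of partitions.
Following \cite[Section 3]{O}, we imitate this at an archimedean place by viewing $K$ inside $\C$ and taking a random dyadic system of square grids.
The sides of the squares are $2^{j+\zeta}$ for $j\in\mathbb Z$, with $\zeta$ uniform in $[0,1)$.
The direction is uniform, and the grids are nested and uniformly shifted at every level.

Let $\Omega$ consist of the non-archimedean places, and of the pairs formed by an archimedean place and a grid system.
The part of $\Omega$ lying over $v$ gets total measure $w_v$.
An integral without further indication is over $\omega\in\Omega$, and $v$ then denotes the place under $\omega$.
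For distinct $x,y\in K$, set $q_\omega(x,y):=\ell_v(x-y)$ if $v$ is non-archimedean.
Otherwise let $q_\omega(x,y)$ be minus the logarithm of the side of the smallest square containing $x$ and $y$.
Also set $q_\omega(x,x):=\infty$.
In both cases $q_\omega(x,z)\geq\min\{q_\omega(x,y),q_\omega(y,z)\}$.

The law of the grid system is invariant under rotations, translations, and dilations.
So at archimedean places the law of $q_\omega(x,y)-\ell_v(x-y)$ is the same for all $x\neq y$.
It has finite variance, because two points at distance $r$ never share a square of side less than $r/2$, and are separated by the grid of side $L$ with probability $O(r/L)$.

Define
\[\phi_\omega(x,\infty):=(-q_\omega(x,0))_+,\qquad
\phi_\omega(x,y):=q_\omega(x,y)+\phi_\omega(x,\infty)+\phi_\omega(y,\infty).\]
This is a substitute for
\[\lambda_v(x,y):=\ell_v(x-y)+\log^+|x|_v+\log^+|y|_v,\]
which satisfies $\lambda_v(1/x,1/y)=\lambda_v(x,y)$.
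At an archimedean place, $\exp(-\lambda_v)$ is within a factor $2$ of the chordal distance on the Riemann sphere.
For $x,y\in K^*$, let $\Delta_\omega(x,y)$ be the sum of the errors $|q_\omega(a,b)-\ell_v(a-b)|$ over the pairs $(a,b)=(x,y),(x,0),(y,0)$, omitting the first if $x=y$.
It vanishes at non-archimedean places and has bounded second moment at archimedean places.

\begin{lemma}\label{lem:phi}
\begin{itemize}
\item[(a)] On $K\cup\{\infty\}$ we have $\phi_\omega\geq0$ and $\phi_\omega(x,z)\geq\min\{\phi_\omega(x,y),\phi_\omega(y,z)\}$.
\item[(b)] There is a function $\beta(x)=h(x)+O(1)$ such that $\int\phi_\omega(x,y)=\beta(x)+\beta(y)$ for all distinct $x,y\in K^*$.
\item[(c)] For distinct $x,y\in K^*$, the numbers $\phi_\omega(x,y)$, $\phi_\omega(x,\infty)$, $\phi_\omega(x,0)$ are within $\Delta_\omega(x,y)$ of $\lambda_v(x,y)$, $\log^+|x|_v$, $\log^+|1/x|_v$, respectively.
\end{itemize}
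\end{lemma}

\begin{proof}
The balls $\{y:q_\omega(x,y)\geq s\}$, labeled by $s$, form a metric tree, and each element of $K\cup\{\infty\}$ gives an end of this tree.
Root it at the ball with $x=0$ and $s=0$.
Then $\phi_\omega(x,y)$ is the length of the common part of the paths from the root to $x$ and to $y$, which gives (a).
By the product formula, $\int q_\omega(x,y)$ equals an absolute constant $\kappa$.
So (b) holds with $\beta(x):=\kappa/2+\int\phi_\omega(x,\infty)$.
Part (c) follows from the definitions, since $\phi_\omega(x,0)=q_\omega(x,0)_+$.
\end{proof}

By (a), the relation $\phi_\omega(x,y)>s$ is an equivalence relation. We call its classes the \emph{cells of depth $s$}.

\subsection{Sets with three labels}

The next lemma replaces the Cauchy-Schwarz step of Theorem \ref{thm:warmup}.
For a random element $X$ of a finite set and a random variable $Y$, let $\cp(X\mid Y)$ be the probability that two copies of $X$, drawn independently given $Y$, are equal.
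For a random vector $u$ in a Hilbert space, write $\Var u:=\E\|u-\E u\|^2$.

\begin{lemma}\label{lem:entropy}
Let $0<\eta<1$ and $\theta:=\eta/5$.
Let $E$ be a set with $|E|\leq n^2$, and let $c_1,c_2,c_3$ be functions on $E$, any two of which together determine an element up to two choices. Assume that
\[|E|^{2-\theta}\geq n^{\eta/2}\,|c_1(E)|\,|c_2(E)|\,|c_3(E)|.\]
Then there are a random element $X$ of $E$ and an integer $j$ depending only on $\eta$ with the following properties, where $c_i$ stands for $c_i(X)$.
\begin{itemize}
\item[(a)] We have $\cp(X\mid c_i)\leq 2n^{-\eta/2}$ for each $i$.
\item[(b)] If $u$ and $u'$ are Hilbert-space-valued functions of $c_1$ and $c_2$, respectively, then $\theta\Var u\leq\E\|u-u'\|^2$.
\item[(c)] For each $i\in\{1,2\}$ there is a random variable $Y$ with $\cp(X\mid c_3,Y)\leq5n^{-\eta/10}$, such that every Hilbert-space-valued function $u$ of $c_i$ with $\E\|u\|^2\leq1$ satisfies
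\[\theta\,\big(\Var\E[u\mid c_3]\big)^j\leq
\Big(\E\big\|\E[u\mid c_3,Y]-\E[u\mid c_3]\big\|^2\Big)^{1/2}.\]
\end{itemize}
\end{lemma}

\begin{proof}
Set $r:=2-\theta$. For a probability distribution $p$ on $E$, let $p_i$ be the law of $c_i$, and let $\Ent$ denote Shannon entropy.
Choose $p$ to maximize
\[\Phi(p):=r\Ent(p)-\Ent(p_1)-\Ent(p_2)-\Ent(p_3),\]
and let $X$ have law $p$. The uniform distribution shows that the maximum $\Phi$ is at least $(\eta/2)\log n$.
Discard the elements with $p(a)=0$. By Lagrange multipliers,
\begin{equation}\label{eq:lagrange}
p(a)^r=\exp(-\Phi)\,p_1(c_1(a))\,p_2(c_2(a))\,p_3(c_3(a))\qquad\text{for all }a\in E.
\end{equation}
Hence
\[\cp(X\mid c_3)=\sum_a\frac{p(a)^2}{p_3(c_3(a))}
\leq\exp(-\Phi)\sum_ap_1(c_1(a))\,p_2(c_2(a))\leq2\exp(-\Phi).\]
By symmetry this proves (a).

For any other distribution $p'$, equation \eqref{eq:lagrange} gives
$\Phi(p')=\Phi-r\KL(p'\|p)+\sum_i\KL(p'_i\|p_i)$, where $\KL$ is relative entropy.
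So $\sum_i\KL(p'_i\|p_i)\leq r\KL(p'\|p)$.
Let $f_i,f_k$ be positive functions of $c_i,c_k$ with $i\neq k$, and take $p'$ proportional to $f_if_kp$.
Then $\log\E f_if_k=\E_{p'}\log(f_if_k)-\KL(p'\|p)$, while Jensen's inequality gives $\E_{p'}\log f_i^r-\KL(p_i'\|p_i)\leq\log\E f_i^r$. Therefore
\begin{equation}\label{eq:hyper}
\E f_if_k\leq\|f_i\|_r\|f_k\|_r .
\end{equation}
Apply this to $f_i=1+\delta u_i$ and $f_k=1+\delta u_k$, where $u_i,u_k$ have mean zero, and compare the terms of order $\delta^2$. We get
\begin{equation}\label{eq:gap}
2\,\E\langle u_i,u_k\rangle\leq(1-\theta)\big(\E\|u_i\|^2+\E\|u_k\|^2\big),
\end{equation}
first for real functions and then, coordinatewise, for vectors. This implies (b).

For (c), let $P_k$ be conditional expectation given $c_k$, and set $M:=P_iP_3P_i$.
This is a positive semidefinite Markov operator.
Set $\tau:=\eta/10$, and choose $j$ with $(1-\theta)^{j-1}\leq\tau/3$.
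Let $Y$ be the result of $j$ steps of the Markov chain $M$, started at $X$.

By \eqref{eq:hyper}, $M$ is a contraction from $L^r$ to $L^{r/(r-1)}$, and it is also a contraction on $L^1$.
By Riesz-Thorin interpolation, for $1\leq s\leq r$ it is a contraction from $L^s$ to $L^{s'}$, where $1-1/s'=(1-1/s)/(1-\theta)$.
So $M^j$ is a contraction from $L^{s}$ to $L^2$ for some $s$ with $1-1/s\leq\tau/3$.
The density of $Y$ with respect to $p$, given $X=a$, is $D(a,\cdot):=M^j(\one_a/p(a))$.
If $p(a)\geq n^{-3}$, it follows that $\|D(a,\cdot)\|_2\leq p(a)^{-(1-1/s)}\leq n^\tau$.
The other elements $a$ have total probability at most $1/n$. Hence
$\P(D(X,Y)>n^{3\tau})\leq2n^{-\tau}$.
Let $\bar D(c_3,\cdot)$ be the density of $Y$ given $c_3$. Then $\P(\bar D(c_3,Y)<n^{-\tau})\leq n^{-\tau}$.
By Bayes' rule, revealing $Y$ in addition to $c_3$ multiplies the conditional probability of the actual value of $X$ by $D/\bar D$. Thus
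\[\cp(X\mid c_3,Y)\leq3n^{-\tau}+n^{4\tau}\cp(X\mid c_3)\leq5n^{-\tau}.\]

Finally, we can assume that $\E u=0$.
By \eqref{eq:gap}, the spectrum of $M$ on functions of mean zero lies in $[0,1-\theta]$.
Since $\E\langle u,Mu\rangle=\Var\E[u\mid c_3]$, the spectral theorem and Jensen's inequality give
\[\theta\big(\Var\E[u\mid c_3]\big)^j\leq\E\langle u-Mu,M^ju\rangle
=\E\langle u-P_3u,M^ju\rangle .\]
The right side equals
$\E\big\langle\E[u\mid c_3,Y]-\E[u\mid c_3],\,u(Y)\big\rangle$.
Since $Y$ has law $p$, Cauchy-Schwarz finishes the proof.
\end{proof}

\subsection{Quantiles}

For a real random variable $Z$ with finitely many values, set $Q_Z(p):=\sup\{s:\P(Z>s)\geq p\}$.
The second part of the next lemma recovers $\ell_v(t)$ from three distributions.

\begin{lemma}\label{lem:quantile}
\begin{itemize}
\item[(a)] With $R:=4(\E|Z|+\E|Z'|)$ we have
\[\int_{1/4}^{3/4}|Q_Z(p)-Q_{Z'}(p)|\,dp\leq\int_{-R}^R|\P(Z>s)-\P(Z'>s)|\,ds.\]
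\item[(b)] Fix $t\in K^*$ and a place $v$, and let $x$ be a random element of a finite subset of $K^*\setminus\{t\}$.
Let $Q,Q',G$ be the quantile functions of $\ell_v(x-t)$, $\ell_v(1/x-1/t)$, $\ell_v(x)$, and set $a:=\ell_v(t)$.
For almost every $p$,
\[Q(p)-Q'(p)=\min\{a,G(p)\}+\max\{a,G(1-p)\},\]
up to an error $O(1)$ if $v$ is archimedean.
\end{itemize}
\end{lemma}

\begin{proof}
The left side in (a) is the area between the graphs of the two tail functions inside the strip $1/4\leq p\leq3/4$.
By Markov's inequality this region lies within $|s|\leq R$.

For (b), set $b:=\ell_v(x)$ and define $\psi$ by
\[\ell_v(x-t)=\min\{a,b\}+\psi,\qquad\text{so that}\qquad \ell_v(1/x-1/t)=\min\{-a,-b\}+\psi.\]
If $v$ is non-archimedean, then $\psi\geq0$, and $\psi>0$ implies $b=a$.
So $\P(\ell_v(x-t)>s)$ equals $\P(b>s)$ for $s<a$, and $\P(\psi>s-a)$ for $s\geq a$.
It follows that $Q(p)=\min\{a,G(p)\}+Q_\psi(p)$.
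In the same way, $Q'(p)=\min\{-a,-G(1-p)\}+Q_\psi(p)$ for almost every $p$, and we subtract.
If $v$ is archimedean, replace $(b,\psi)$ by $(a,\psi_+)$ when $|a-b|<\log2$, and by $(b,0)$ otherwise.
This changes all variables, and hence all quantiles, by $O(1)$, and the same argument applies.
\end{proof}

\section{Main bound}\label{sec:main}

We prove Theorem \ref{thm:intro} in the following equivalent form.

\begin{theorem}\label{thm:main}
Let $0<\eta<1$. If $n$ is sufficiently large and $A,B\subset\C\setminus\{0\}$ have $n$ elements each, then
\[|A-B|\cdot|1/A-1/B|>n^{3-\eta}.\]
\end{theorem}

As in Section \ref{sec:warmup}, we label a pair $(x,t)$ by $x-t$, by $1/x-1/t$, and by $t$.
The role of the numerator $\nu$ is played by the \emph{profile} of the pair, which records the deep cells that contain both $x$ and $t$.
Lemma \ref{lem:entropy} provides a random pair whose profile is almost constant.
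The product formula then forces $x$ to remain equidistributed even after we reveal $t$ and further information.
By Lemma \ref{lem:entropy}(c) this makes $t$ almost constant, which turns out to be impossible.

\begin{proof}
Suppose that there is a sequence of counterexamples with $n\to\infty$.
Asymptotic notation refers to this sequence, and may depend on $\eta$.

\paragraph{Normalizing.}
By deleting elements, we make $A$ and $B$ disjoint, each of size at least $n/3$.
Consider the $\Q$-algebra generated by the elements of $A\cup B$, their inverses, and the inverses of their nonzero differences.
Its quotient by a maximal ideal is a number field $K$.
The quotient map is injective on $A\cup B$ and does not increase $|A-B|$ or $|1/A-1/B|$.
So we can assume that $A,B\subset K^*$.

Call a subset of $A$ or of $B$ \emph{large} if it has at least $n^{1-\eta/10}$ elements. Define $H\geq1$ by
\[H-1:=\min_{Z\text{ large}}\ \max_{x,y\in Z}h(x/y).\]
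Say that the minimum is attained by $Z\subset A$.
After dividing $A$ and $B$ by an element of $Z$, all elements of $Z$ have height less than $H$.
By Lemma \ref{lem:cover}, every large $T\subset B$ contains an element of height $O(H)$.
So all but $o(n)$ elements of $B$ have height $O(H)$.
Applying Lemma \ref{lem:cover} with these elements in the role of $Z$, we get the same for $A$.
We delete the exceptions, so that
\begin{equation}\label{eq:height}
h(x)=O(H)\qquad\text{for all }x\in A\cup B.
\end{equation}
Passing to a subsequence, we can assume that either $H=O(1)$ or $H\to\infty$.

Let $\mu$ be the average of the uniform distributions on $A$ and on $B$, and let $m_v$ be a median of $\ell_v$ under $\mu$.
Call $x$ \emph{central} if $\sum_vw_v|\ell_v(x)-m_v|<H-1$.
Two central elements satisfy $h(x/y)<H-1$, so $A$ and $B$ each have fewer than $n^{1-\eta/10}$ central elements.

\paragraph{Deep and shallow cells.}
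Set $\alpha:=1/\log n$. Let $\sigma_v$ be the least $s\geq0$ such that
\[\mu\{y:\lambda_v(x,y)>s\}\leq\alpha\qquad\text{for all }x\in A\cup B.\]
Cells of depth less than $\sigma_v$ are \emph{shallow}, and the others are \emph{deep}.
For $0\leq s<\sigma_v$, two independent samples from $\mu$ are, with probability at least $\alpha^2/2$, distinct and satisfy $\lambda_v>s$ (or $\lambda_v>s-O(1)$ if $v$ is archimedean).
For distinct elements we have $\sum_vw_v(\lambda_v)_+=O(H)$ by \eqref{eq:height}. Hence
\begin{equation}\label{eq:sigma}
\sum_vw_v\sigma_v=O(H\log^2n).
\end{equation}
At an archimedean place, a chordal ball of radius $O(\exp(L-\sigma_v))$, with $L\geq0$, can be cut into $O(\exp(2L))$ parts that are so small that each has $\mu$-measure at most $\alpha$. So
\begin{equation}\label{eq:cover}
\mu\{y:\lambda_v(x,y)>\sigma_v-L\}=O(\alpha\exp(2L)).
\end{equation}
Taking $L=\sigma_v+1$ shows that $\sigma_v\to\infty$, uniformly over the archimedean places.

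For $x,y\in A\cup B$, define
\[\err(x,y):=\int\big(|\ell_v(x)|+|\ell_v(y)|+\Delta_\omega(x,y)\big)\,
\one\big[\max\{\phi_\omega(x,y),\lambda_v(x,y)\}>\sigma_v\big].\]
Fix $x$ and draw $y$ from $\mu$.
At a non-archimedean place the indicator is nonzero with probability at most $\alpha$.
At an archimedean place, with a random grid, this probability is $O(\alpha\exp(2L)+L^{-2})$ by \eqref{eq:cover} and Lemma \ref{lem:phi}(c). This is $o(1)$ for $L=\frac14\log(1/\alpha)$.
Using \eqref{eq:height}, the symmetry in $x$ and $y$, and Cauchy-Schwarz for the term $\Delta_\omega$, we obtain
\begin{equation}\label{eq:err}
\E_{\mu\times\mu}\err=o(H).
\end{equation}

The \emph{profile} of a pair of distinct elements is the function
$\pi_\omega(x,y):=(\phi_\omega(x,y)-\sigma_v)_+$.
Both $\ell_v(x-y)$ and $\ell_v(1/x-1/y)$ lie between $\lambda_v(x,y)-|\ell_v(x)|-|\ell_v(y)|$ and $\lambda_v(x,y)$.
So each difference approximately determines the profile:
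\begin{equation}\label{eq:profile}
\int\big|\pi_\omega(x,y)-(\ell_v(d)-\sigma_v)_+\big|\leq\err(x,y)
\qquad\text{for }d=x-y\text{ and }d=\tfrac1x-\tfrac1y .
\end{equation}

To handle the shallow cells, consider the triples $(\omega,s,C)$, where $0<s<\sigma_v$ and $C$ is a cell of depth $s$.
Give them the product of the measure on $\Omega$, Lebesgue measure, and counting measure.
Let $\kk(x)$ be the indicator function of the triples with $x\in C$. In $L^2$ we have
\[\langle\kk(x),\kk(y)\rangle=\int\min\{\phi_\omega(x,y),\sigma_v\}.\]
Set $\cc:=\E_\mu\kk$ and
\[S(x,y):=\langle\kk(x)-\cc,\kk(y)-\cc\rangle,\qquad
\gamma(x):=\beta(x)-\langle\kk(x),\cc\rangle+\tfrac12\|\cc\|^2 .\]
Lemma \ref{lem:phi}(b) now reads
\begin{equation}\label{eq:identity}
S(x,y)+\int\pi_\omega(x,y)=\gamma(x)+\gamma(y)\qquad\text{for }x\neq y.
\end{equation}
By Lemma \ref{lem:phi}(b), \eqref{eq:height}, and \eqref{eq:sigma}, we have $\langle\kk(x),\cc\rangle=O(H)$.
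Hence $S\geq-O(H)$, and $S(x,x)=O(H\log^2n)$.

\paragraph{Good pairs.}
Let $\cc_A,\cc_B$ be the averages of $\kk$ over $A$ and $B$.
The average of $S$ over $A\times B$ is $-\frac14\|\cc_A-\cc_B\|^2\leq0$.
By \eqref{eq:err}, there is a $\delta=o(1)$ with $\delta\geq1/\log n$ such that the average of $\err$ over $A\times B$ is at most $\delta^2H$.
So $S+\err/\delta$ has average at most $\delta H$, and it is bounded below by $-O(H)$.
It follows that $S+\err/\delta\leq2\delta H$ for $\Omega(\delta n^2)$ pairs in $A\times B$.
We discard the pairs with a central element, and interchange $A$ and $B$ if necessary.
This leaves a set $E\subset A\times B$ of $n^{2-o(1)}$ pairs $(x,t)$, for which $t$ is not central and, uniformly,
\begin{equation}\label{eq:good}
S(x,t)\leq o(H),\qquad\err(x,t)=o(H),\qquad\gamma(x)\leq\gamma(t).
\end{equation}
By \eqref{eq:identity}, these pairs satisfy
\begin{equation}\label{eq:heavy}
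\int\pi_\omega(x,t)\geq2\gamma(x)-o(H).
\end{equation}

Label $(x,t)\in E$ by $c_1:=x-t$, $c_2:=1/x-1/t$, and $c_3:=t$.
Any two labels determine the pair up to two choices.
We have $|c_1(E)||c_2(E)||c_3(E)|\leq n^{4-\eta}$ and $|E|^{2-\theta}=n^{4-2\eta/5-o(1)}$, so Lemma \ref{lem:entropy} applies.
From now on, $X=(x,t)$ is the random pair that it provides.

Represent a nonnegative function $g$ on $\Omega$ by the indicator function of $\{(\omega,s):0<s<g(\omega)\}$.
This turns $L^1$ distances into squared $L^2$ distances.
Apply Lemma \ref{lem:entropy}(b) to the vectors representing $(\ell_v(c_1)-\sigma_v)_+$ and $(\ell_v(c_2)-\sigma_v)_+$.
By \eqref{eq:profile} and \eqref{eq:good}, the profiles of two independent copies of $X$ are at expected $L^1$ distance $o(H)$.
So there is a fixed profile $\bar\pi$ with
\begin{equation}\label{eq:constant}
\E\int|\pi_\omega(x,t)-\bar\pi_\omega|=o(H).
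\end{equation}

\paragraph{Equidistribution.}
Let $Y$ be a constant, or one of the two variables from Lemma \ref{lem:entropy}(c).
In each case $\cp(X\mid t,Y)=O(n^{-\eta/10})$.
Let $x,x_1$ be independent copies of $x$ given $(t,Y)$.
If $x\neq x_1$, set
\[W:=\int\Big(\pi_\omega(x,x_1)-\min\{\pi_\omega(x,t),\pi_\omega(x_1,t)\}\Big)\geq0,\]
and otherwise set $W:=0$.
Thus $W$ measures the deep cells that contain $x$ and $x_1$ but not $t$.
For $x\neq x_1$, we use $\min\{a,b\}=\frac12(a+b-|a-b|)$ together with \eqref{eq:identity} and \eqref{eq:heavy} to get
\[S(x,x_1)+W\leq\frac12\int|\pi_\omega(x,t)-\pi_\omega(x_1,t)|+o(H).\]
By \eqref{eq:constant}, the right side has expectation $o(H)$.
The event $x=x_1$ contributes $O(n^{-\eta/10}H\log^2n)=o(H)$ to $\E S(x,x_1)$.
Since the conditional expectation of $S(x,x_1)$ is a squared norm, we conclude that
\begin{equation}\label{eq:equi}
\E\big\|\E[\kk(x)\mid t,Y]-\cc\big\|^2=o(H)\qquad\text{and}\qquad\E W=o(H).
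\end{equation}
We now derive a contradiction in each of the two cases for $H$.

\paragraph{Bounded heights.}
Suppose that $H=O(1)$. In this case we only use the archimedean places.
For a distribution $\rho$ on $A\cup B$ and $\xi\in\C$, let $\hat\rho_v(\xi):=\E_\rho\exp(i\re(\xi x))$, computed in the embedding at $v$.
Let $\rho$ be the conditional law of $x$ given $(t,Y)$. We claim that
\begin{equation}\label{eq:fourier}
\E\sum_{v\mid\infty}w_v\sup_{|\xi|\leq1}|\hat\rho_v(\xi)-\hat\mu_v(\xi)|=o(1).
\end{equation}

Fix a large $R$. By \eqref{eq:height},
$\sum_{v\mid\infty}w_v\,\mu\{|x|_v>R\}=O(1/\log R)$.
With probability $1-O(1/R)$, the disc $|z|\leq R$ lies in a grid square of side at most $R^2$, and then $\phi_\omega(z,\infty)\leq2\log R$ on the disc.
For such a grid, take a depth $s$ between $5\log R$ and $5\log R+1$.
The cells of depth $s$ that meet the disc have diameter $O(1/R)$, and there are $O_R(1)$ of them.
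They are shallow for large $n$, because $\sigma_v\to\infty$.
The supremum in \eqref{eq:fourier} is therefore
\[O\Big(1/R+\mu\{|x|_v>R\}+\sum_C|\rho(C)-\mu(C)|\Big),\]
where the sum is over these cells.
Averaging over $v$, the grid, and $s$, and using \eqref{eq:equi}, we bound \eqref{eq:fourier} by $O(1/\log R)+o(1)$.
Since $R$ is arbitrary, the claim follows.

Consider the function $u(v,\xi):=\exp(i\re(\xi(x-t)))$, as a vector in $L^2$ over the archimedean places and the disc $|\xi|\leq1$.
It depends only on $c_1$.
By \eqref{eq:fourier}, both $\E[u\mid t,Y]$ and $\E[u\mid t]$ are within $o(1)$ of $\hat\mu_v(\xi)\exp(-i\re(\xi t))$ in mean square.
So Lemma \ref{lem:entropy}(c) gives $\Var\E[u\mid t]=o(1)$.
If $t_1$ is an independent copy of $t$, this means that
\[\E\sum_{v\mid\infty}w_v\int_{|\xi|\leq1}|\hat\mu_v(\xi)|^2\,
\big|1-\exp(i\re(\xi(t-t_1)))\big|^2\,d\xi=o(1).\]
By \eqref{eq:height}, there are a constant $\xi_0>0$ and a set of archimedean places of weight at least $1/2$, at which $|\hat\mu_v(\xi)|\geq1/2$ for all $|\xi|\leq\xi_0$.
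At these places the inner integral is $\Omega(\min\{1,|t-t_1|_v^2\})$.
So with probability $1-o(1)$, we have $|t-t_1|_v=o(1)$ at places of total weight at least $1/4$.
If $t\neq t_1$, this gives $h(t-t_1)\to\infty$, which contradicts \eqref{eq:height}.
But Cauchy-Schwarz gives $\P(t=t_1)\leq\cp(t\mid c_1)=\cp(X\mid c_1)=o(1)$. This rules out the first case.

\paragraph{Unbounded heights.}
Suppose that $H\to\infty$, so that errors of size $O(1)$ are negligible.
For $z\in\{t,0,\infty\}$, consider the vector $J_z(\omega,s):=\one[\phi_\omega(x,z)>s]$, where $s>0$.
We claim that
\begin{equation}\label{eq:J}
\E\big\|\E[J_z\mid t,Y]-N_z\big\|^2=o(H),
\end{equation}
where $N_t$ depends only on $t$, and $N_z=\E_\mu J_z$ for $z\in\{0,\infty\}$.

For $s<\sigma_v$, we let $N_z(\omega,s)$ be the $\mu$-measure of the cell of $z$ in all three cases, and we apply \eqref{eq:equi}.
For $s\geq\sigma_v$ and $z=t$, we let $N_t(\omega,s):=\one[s<\sigma_v+\bar\pi_\omega]$, and we apply \eqref{eq:constant}.
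For $s\geq\sigma_v$ and $z\in\{0,\infty\}$, both vectors in \eqref{eq:J} are small.
Indeed, the expected squared norm of this part of $\E[J_z\mid t,Y]$ is the expected measure of the deep cells that contain $z$, $x$, and $x_1$.
The event $x=x_1$ contributes $o(H)$. Otherwise, the cells that do not contain $t$ contribute at most $W$, and those that do contribute at most $\err(x,t)$, by Lemma \ref{lem:phi}(c).
Likewise, this part of $N_z$ has squared norm at most $\E_{\mu\times\mu}\err$.
So \eqref{eq:J} follows from \eqref{eq:err}, \eqref{eq:good}, and \eqref{eq:equi}.

Next consider $u(\omega,s):=\one[\ell_v(x-t)>s]-\one[s<0]$, for all real $s$.
This vector depends only on $c_1$, and $\|u\|^2=2h(x-t)=O(H)$.
Replacing $\ell_v(x-t)$ by
$q_\omega(x,t)=\phi_\omega(x,t)-\phi_\omega(x,\infty)-\phi_\omega(t,\infty)$
changes $u$ by a vector of norm $O(1)$.
With $F:=\phi_\omega(t,\infty)$, Lemma \ref{lem:phi}(a) gives for almost every $s$ that
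\[\one[q_\omega(x,t)>s]=
\begin{cases}
J_t(\omega,s+2F)&\text{if }s>-F,\\
1-J_\infty(\omega,-s)&\text{if }s<-F.
\end{cases}\]
So \eqref{eq:J}, applied to $Y$ and to a constant, shows that $\E\|\E[u\mid t,Y]-\E[u\mid t]\|^2=o(H)$.
Lemma \ref{lem:entropy}(c), after rescaling $u$, yields $\Var\E[u\mid t]=o(H)$.
The same argument works for $\ell_v(1/x-1/t)$, with $c_2$ and $0$ in place of $c_1$ and $\infty$.
Moreover, $\one[q_\omega(x,0)>s]$ equals $J_0(\omega,s)$ for $s>0$, and $1-J_\infty(\omega,-s)$ for almost every $s<0$.
So \eqref{eq:J} also gives
\begin{equation}\label{eq:G}
\E\sum_vw_v\int_{-\infty}^\infty\big(\P(\ell_v(x)>s\mid t)-\mu\{\ell_v>s\}\big)^2\,ds=o(H).
\end{equation}

Let $Z_v$ be any one of $\ell_v(x-t)$, $\ell_v(1/x-1/t)$, and $\ell_v(x)$, and let $t_1$ be an independent copy of $t$.
We have shown that the conditional tail functions of $Z_v$ given $t$ and given $t_1$ are at expected squared $L^2$ distance $o(H)$.
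Also $\sum_vw_v\E|Z_v|=O(H)$.
By Lemma \ref{lem:quantile}(a) and Cauchy-Schwarz, the corresponding quantile functions satisfy
\[\E\sum_vw_v\int_{1/4}^{3/4}|Q_{Z_v\mid t}(p)-Q_{Z_v\mid t_1}(p)|\,dp=o(H).\]
For $p<1/2$ we have $G(1-p)\leq G(p)$, so the right side in Lemma \ref{lem:quantile}(b) increases with slope at least $1$ in $a$.
It is also $1$-Lipschitz in each of $G(p)$ and $G(1-p)$.
Integrating over $1/4<p<1/2$, we obtain $\E\sum_vw_v|\ell_v(t)-\ell_v(t_1)|=o(H)$.
Hence there is a fixed $t_0\in c_3(E)$ with
\begin{equation}\label{eq:t0}
\E\,h(t/t_0)=o(H).
\end{equation}

It remains to show that $t_0$ is central.
Now let $(x,t)$ and $(x_1,t_1)$ be copies of $X$ that are independent given $c_1$, so that $x-x_1=t-t_1$.
By Lemma \ref{lem:entropy}(a) we have $t\neq t_1$ with probability $1-o(1)$, and in that case
\[h\Big(\frac{x-x_1}{t_0}\Big)=h\Big(\frac t{t_0}-\frac{t_1}{t_0}\Big)
\leq h(t/t_0)+h(t_1/t_0)+\log2.\]
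We have $\ell_v(x-x_1)\geq\min\{\ell_v(x),\ell_v(x_1)\}$, up to $\log 2$ at archimedean places.
So \eqref{eq:t0}, together with \eqref{eq:height} when $t=t_1$, gives
\[\E\sum_vw_v\big(\min\{\ell_v(x),\ell_v(x_1)\}-\ell_v(t_0)\big)_+=o(H).\]
By Cauchy-Schwarz, $\ell_v(x)$ and $\ell_v(x_1)$ both exceed $s$ with probability at least $\P(\ell_v(x)>s)^2$.
Combining this with \eqref{eq:G}, we get
\[\sum_vw_v\int_{\ell_v(t_0)}^\infty\mu\{\ell_v>s\}^2\,ds=o(H).\]
The integrand is at least $1/4$ for $s<m_v$, so $\sum_vw_v(m_v-\ell_v(t_0))_+=o(H)$.
The same argument with $c_2$ in place of $c_1$, and all elements replaced by their reciprocals, gives $\sum_vw_v(\ell_v(t_0)-m_v)_+=o(H)$.
Since $H\to\infty$, the element $t_0$ is central for large $n$.
This contradicts the construction of $E$, and the theorem follows.
\end{proof}

\section{Applications}\label{sec:applications}

\paragraph{M\"obius functions.}
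Every non-affine M\"obius function is a reciprocal in suitable coordinates.
This gives the sharp form of the Elekes-Nathanson-Ruzsa inequality for all such functions, with constants that do not depend on the function.

\begin{theorem}
Let $f(z)=(az+b)/(cz+d)$ with $c\neq0$ and $ad\neq bc$.
Let $A,B\subset\C\setminus\{-d/c\}$ with $|A|=|B|=n$. For every $\eps>0$, the products
\[|A+B|\cdot|f(A)+f(B)|\qquad\text{and}\qquad|A-B|\cdot|f(A)-f(B)|\]
are $\Omega_\eps(n^{3-\eps})$, and $|A+f(A)|=\Omega_\eps(n^{3/2-\eps})$.
\end{theorem}

\begin{proof}
Write $f(z)=z_1+\rho^2/(z-z_0)$ with $\rho\neq0$, and set $A':=(A-z_0)/\rho$ and $B':=(B-z_0)/\rho$.
Then $A=z_0+\rho A'$ and $f(A)=z_1+\rho\cdot(1/A')$, and similarly for $B$.
Apply Theorem \ref{thm:intro} to the pairs $(A',B')$, $(A',-B')$, and $(A',1/A')$.
\end{proof}

\paragraph{Chords of a conic.}
The chords spanned by $n$ points on a conic can meet a tangent line in only $O(n)$ points.
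The next statement gives the sharp bound on how well this can be done for two tangent lines at once.

\begin{theorem}
Let $P$ be a set of $n\geq4$ points on an irreducible conic in the complex projective plane, and let $L_1,L_2$ be distinct tangent lines of the conic.
Let $N_i$ be the number of points in which $L_i$ meets the lines spanned by $P$.
Then $N_1N_2=\Omega_\eps(n^{3-\eps})$ for every $\eps>0$.
\end{theorem}

\begin{proof}
Choose coordinates in which the conic is $y=x^2$, the line $L_1$ is at infinity, and $L_2$ is the $x$-axis.
Remove the two points of tangency from $P$, and choose disjoint sets $A,B$ of $\lfloor(n-2)/2\rfloor$ first coordinates of the remaining points.
The line through $(a,a^2)$ and $(b,b^2)$ is $y=(a+b)x-ab$.
It meets $L_1$ in the point given by the slope $a+b$, and it meets $L_2$ in the point with $1/x=1/a+1/b$.
So $N_1\geq|A+B|$ and $N_2\geq|1/A+1/B|$, and Theorem \ref{thm:intro} applies.
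\end{proof}

\end{document}
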